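# Cohomology of line bundles on point–line flag varieties in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the characters of all cohomology groups of all line bundles on the flag variety $\mathrm{Fl}(1,2;n)$, for every $n$ and every prime $p$. Equivalently, we compute the cohomology tables of all symmetric powers of the cotangent bundle of projective space. The answer is an explicit recursion with one step for each $p$-adic digit. It comes from a structure theorem for the cohomology of the Frobenius kernels of $\mathbb G_a$. We also prove that the Plücker algebra of $\mathrm{Gr}(2,m)$ has finite $F$-representation type in every characteristic.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Two basic problems are open in general ([GRV]; [KMRR, Problems 1.1 and 1.2]):

1. Describe the cohomology of line bundles on flag varieties.
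2. For a polynomial functor $\mathcal P$, describe the cohomology of all twists of $\mathcal P(\Omega)$ on projective space.

The general results include Kempf's vanishing theorem and Andersen's criterion for $H^1\neq0$ [A]. The group $\mathrm{SL}_3$ was treated by Griffith, Donkin and Liu [G, D2, L1].

Liu and Liu–Polo [L2, LP] studied the point–hyperplane variety $\mathrm{Fl}(1,n-1;n)$, which corresponds to the divided powers of $\Omega$. Gao and Raicu [GR] determined vanishing on it. Kyomuhangi, Marangone, Raicu and Reed [KMRR] then determined the characters. As they note, this was the first nontrivial infinite family of Picard rank two for which Problem 1 was solved, and Problem 2 was solved only for exterior and divided powers.

We solve Problem 2 for symmetric powers, and with it Problem 1 for $\mathrm{Fl}(1,2;n)$. A line bundle on the point–hyperplane variety has at most two nonzero cohomology groups. Here their number is unbounded as $n$ grows, and their degrees need not form an interval. Raicu and VandeBogert [RV] discovered this when they computed the stable cohomology of the single twist $\mathrm{Sym}^d\Omega$. Problem 1 for complete flags with $n\ge4$ remains open.

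### The recursion

Let $\Lambda$ be the ring of symmetric polynomials in $v_1,\dots,v_n$ over $\mathbb Z$, and put $\chi_c=z^c+z^{c-2}+\dots+z^{-c}$. We define series $g_r\in\Lambda[z^{\pm1}][[t]]$, starting from $g_0=0$.

Given $g_r$, put
$$q=p^r,\qquad Q=p^{r+1},\qquad u=t^2z^{-2Q},$$
and call $\nu+iQ$ the **level** of the monomial $t^iz^\nu$. Write
$$f=(1+tz^{-2q})\,g_r\prod_{a=1}^n\frac{1-(v_a/z)^Q}{1-(v_a/z)^q}=f^++f^-,\tag{1}$$
where $f^+$ contains the terms of level $\ge0$ and $f^-$ those of level $<0$.

There are $2Q$ monomials $t^iz^\nu$ with $i\in\{1,2\}$ and level in $[0,Q)$. Their exponents $\nu$ are $-1,\dots,-2Q$. Let $b$ be the unique $\Lambda$-linear combination of them such that
$$(b+f^+)\big|_{t=-1}\equiv(1-z^{-2})\prod_{a=1}^n\Big(\sum_{c=0}^{Q-2}\chi_c\,v_a^c\Big)\pmod{z^{2Q}-1}.\tag{2}$$
Finally set
$$g_{r+1}=\frac{f^++b}{1-u}+\Big[\,t\,f^-\,(u^{-1}+u^{-2}+\cdots)\Big]_{\ge1},\tag{3}$$
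where the bracket keeps the positive powers of $t$. By Lemma 1 below, each step is a finite computation with rational functions.

### Results

Let $V=k^n$ with $n\ge3$, let $\mathbb P=\operatorname{Proj}\operatorname{Sym}V$, and let $\mathcal R=\Omega(1)=\ker(V\otimes\mathcal O\to\mathcal O(1))$. Then $\mathrm{Fl}=\mathbb P(\mathcal R)$ is the variety $\mathrm{Fl}(1,2;n)$. Its line bundles $\mathcal O(e,d)$ correspond to the weights $(e,d,0,\dots,0)$. For $d\ge0$,
$$H^i(\mathrm{Fl},\mathcal O(e,d))=H^i(\mathbb P,\mathrm{Sym}^d\mathcal R\otimes\mathcal O(e)).$$
Let $h^i(e,d)$ be the $\mathrm{GL}_n$-character of this group. Let $s_{(e,d)}$ be the Euler characteristic, given by Weyl's formula.

**Theorem A.** *Let $d\ge0$, $e\in\mathbb Z$ and $p^r>d$. For $1\le i\le n-2$, the character $h^i(e,d)$ is the homogeneous part of degree $e+d$ of the coefficient of $t^iz^{e-d}$ in $g_r$.*

This determines all cohomology characters on $\mathrm{Fl}$, as follows.

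- For $d\ge0$, we have $h^0(e,d)=s_{(e,d)}$ if $e\ge d$ and $h^0(e,d)=0$ otherwise. Also $h^i=0$ for $i\ge n$, so $h^{n-1}$ is given by $\sum(-1)^ih^i=s_{(e,d)}$.
- For $1-n<d<0$, all cohomology vanishes.
- For $d\le1-n$, use Serre duality, with $\omega_{\mathrm{Fl}}=(\det V)^2\otimes\mathcal O(-n-1,1-n)$.

Pushing forward to $\mathrm{Gr}(2,n)$ gives the cohomology of all twisted symmetric and divided powers of the tautological bundle of rank two. Together with [KMRR], Theorem A covers every partial flag variety of $\mathrm{GL}_4$ other than the complete one.

We deduce Theorem A from a structural result. Let $U=\mathbb G_a$ act on
$$S=k[x_1,\dots,x_n,y_1,\dots,y_n]\qquad\text{by}\qquad x_a\mapsto x_a,\quad y_a\mapsto y_a+sx_a.$$
Give $x_a$ the character $v_az$ and $y_a$ the character $v_az^{-1}$. Let $U_r$ be the $r$-th Frobenius kernel of $U$, and put
$$S_r=k[x_a^q,y_a^q]_{1\le a\le n},\qquad C_r=S_r/(x_1^q,\dots,x_n^q).$$
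The group $U$ acts trivially on $C_r$. Let $\mathcal A_r$ be the category of multigraded $U/U_r$-equivariant $S_r$-modules.

**Theorem B.** *There are finite-dimensional graded vector spaces $G_r^i$, with trivial $U$-action, and an isomorphism in $D^+(\mathcal A_r)$*
$$\tau_{\ge1}R\Gamma(U_r,S)\;\cong\;\bigoplus_{i\ge1}G_r^i\otimes C_r[-i].$$
*Moreover $\sum_i t^i\operatorname{ch}G^i_r=g_r$.*

**Theorem C.** *The following hold in every characteristic $p>0$.*

1. *The Plücker algebra $R$ of $\mathrm{Gr}(2,n+1)$ has finite $F$-representation type. That is, up to shift, only finitely many indecomposable graded modules occur as summands of the $F^r_*R$, $r\ge0$.*
2. *There are square matrices $M_\delta$ for $\delta\in\{0,\dots,p-1\}^2$, a row vector $w$, and column vectors $c_{i,\sigma}$ for $\sigma\in\{0,-1\}^2$, all with nonnegative integer entries, such that*
$$\dim H^i(\mathrm{Fl},\mathcal O(\lambda))=w\,M_{\delta_0}\cdots M_{\delta_{r-1}}\,c_{i,\sigma}\qquad\text{for }\lambda=\sum_{j<r}p^j\delta_j+p^r\sigma.$$
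*In particular, a finite automaton reading the digits of $\lambda$ decides whether $H^i$ vanishes.*

Raedschelders, Špenko and Van den Bergh [RSV] proved finite $F$-representation type for $\mathrm{Gr}(2,m)$ when $p\ge\max(m-2,3)$; see also [Ly] on Frobenius multiplicities. Their work studies $S$ through tilting modules, Tate cohomology and formality, and Section 6 follows their idea of recovering invariants as syzygies of higher cohomology. The new ingredient here is a pair of opposite weight estimates (Proposition 5). Together these determine the transgressions in the passage from $U_r$ to $U_{r+1}$ and force formality, with no restriction on $p$.

**Examples.** At $v=0$ one finds $f^-=0$ and $b=tz^{-2q}+u$. Hence
$$1+g_r|_{v=0}=\prod_{j<r}\frac{1+tz^{-2p^j}}{1-t^2z^{-2p^{j+1}}},$$
which recovers the formula of [RV] for $\mathrm{Sym}^d\Omega$.

For $p=2$ one has $g_1=tz^{-2}/(1-tz^{-2})$. In the degree-four part of the coefficient of $tz^{-2}$ in $g_2$, the term $b$ contributes $m_{211}+2m_{1111}$ and the bracket in (3) contributes $m_{22}$. Here the $m_\mu$ are monomial symmetric functions. The sum is $s_{(2,2)}$, the classical value of $h^1(1,3)$.

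## 2. Preliminaries

All modules are graded. A vector of character $v^\mu z^\nu$ has *degree* $|\mu|$ and *weight* $\nu$. We write $Mv^\mu z^\nu$ for a shift of grading, and often suppress $v^\mu$. The coordinate $s$ of $U$ has degree $0$ and weight $-2$. Everything is defined over $\mathbb F_p$, and we use the $k$-linear Frobenius. Throughout, $q=p^r$ and $Q=pq$.

**Lemma 1.** *The recursion is well defined, and for every $r$:*

1. *each monomial $t^jz^\nu$ of $g_r$ has $j\ge1$ and $\nu\ge-(j+n)q$;*
2. *$g_r\prod_{j=1}^r(1-t^2z^{-2p^j})$ and $(1-z^{-2q})\,g_r|_{t=-1}$ are Laurent polynomials.*

*Proof.* Assume this for $r$. A monomial of $f$ arising from a term $t^jz^\nu$ of $g_r$ has level at least $j(Q-q)-nQ$. So $f^-$ is a Laurent polynomial. By (2) of the hypothesis, so is $f|_{t=-1}$, and hence so is $f^+|_{t=-1}$. Thus $b$ is defined. Since $u$ has level $0$, every term in formula (3) has level $\ge-nQ$. Both assertions for $r+1$ now follow from that formula. ∎

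### Theorem B implies Theorem A

Consider the Čech complex of the cover of $\operatorname{Spec}S\setminus V(x_1,\dots,x_n)$ by the sets $x_a\ne0$. Its cohomology is $S$ in cohomological degree $0$, and otherwise lies in cohomological degree $n-1$.

After inverting $x_a$, the group $U$ acts on $y_a/x_a$ by translation and fixes the $y_c-(x_c/x_a)y_a$. So the terms of the complex are $U$-acyclic. Their invariants form the Čech complex of $\bigoplus_{e\in\mathbb Z,\,d\ge0}\mathrm{Sym}^d\mathcal R\otimes\mathcal O(e)$. Therefore
$$H^i(U,S)=\bigoplus_{e,d}H^i(\mathbb P,\mathrm{Sym}^d\mathcal R\otimes\mathcal O(e))\qquad(i\le n-2),$$
and the summand $(e,d)$ has degree $e+d$ and weight $e-d$.

In the grading by $d$, the elements $x_a,y_a,s$ have degrees $0,1,1$. The Hochschild complexes of $U$ and of $U_r=\operatorname{Spec}k[s]/(s^q)$ with coefficients in $S$ therefore live in $d\ge0$ and agree for $d<q$. In this range $G_r^i\otimes C_r$ agrees with $G^i_r$. ∎

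### Tate cohomology

Let $W$ be the standard representation of $\mathrm{SL}_2\supset U$, so that $S=\operatorname{Sym}(V\otimes W)$. A superscript $(r)$ denotes a Frobenius twist. Put $\Gamma=U_{r+1}/U_r$. Its distribution algebra is $k[E]/(E^p)$, where $E$ raises weights by $2q$.

For $m\in\mathbb Z$ put $\tau_{2m}=-2mQ$ and $\tau_{2m+1}=-2mQ-2q$. For $l\in\mathbb Z$ let
$$I^l=(\mathrm{Sym}^{p-1}W)^{(r)}z^{\tau_l-(p-1)q}.$$
The maps $E$ and $E^{p-1}$, used alternately, make $I$ an exact complex of $U/U_r$-modules. Each $I^l$ is free of rank one over $k[E]/(E^p)$, with invariants of weight $\tau_l$. The subcomplex $I^{\ge0}$ resolves $k$.

For a bounded below complex $M$, define
$$\Phi M=(M\otimes I^{\ge0})^\Gamma\ \subset\ \hat\Phi M=(M\otimes I)^\Gamma,$$
totalizing with direct sums. The functors $(-\otimes I^l)^\Gamma$ are exact, and an acyclic $M$ is the union of its bounded acyclic truncations. So $\Phi$ and $\hat\Phi$ define triangulated functors $D^+(\mathcal A_r)\to D(\mathcal A_{r+1})$. The same holds for graded $U/U_r$-modules with no $S_r$-structure.

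We have $\Phi=R\Gamma(\Gamma,-)$. Thus $X_r=R\Gamma(U_r,S)$ satisfies $X_{r+1}=\Phi X_r$. For a module $M$, the groups $\hat H^i(M)=H^i(\hat\Phi M)$ are its Tate cohomology. They satisfy $\hat H^{i+2}(M)=\hat H^i(M)z^{-2Q}$, and $\tau_{\ge1}\Phi M=\tau_{\ge1}\hat\Phi M$.

A class of weight $\nu$ in $H^i$ of a complex has **level** $\nu+iQ$. We say that a complex has level $<c$, or level $\ge c$, if all its nonzero homogeneous cohomology classes do. The shift $[1]$ lowers levels by $Q$.

## 3. Two weight estimates

We use the following standard facts about finite-dimensional $\mathrm{SL}_2$-modules ([D1], [R], [J, II.4 and II.E]). A module is *good* if it has a filtration by symmetric powers of $W$. It is *tilting* if it and its dual are good.

- Both classes are closed under tensor products.
- A good module has a finite left resolution by tilting modules, with good syzygies.
- The indecomposable tilting modules $T(c)$ satisfy $T(c)=\mathrm{Sym}^cW$ for $c\le p-1$, and
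$$T(p-1+a+pm)=T(p-1+a)\otimes T(m)^{(1)}\qquad(0\le a\le p-1,\ m\ge0).$$
- For such $a$, the module $T(p-1+a)$ is free over $U_1$, and its $U_1$-invariants have weights $p-1\pm a$.

The letters $T,T',T_j$ always denote tilting modules.

**Lemma 2.** *The weights of $\hat H^i(U_1,T)$ lie in $[-ip,\,-(i-1)p-2]$ for all $i\in\mathbb Z$. The complex $R\Gamma(U_1,T)$ of $U/U_1$-modules is isomorphic to a direct sum of*

- *modules $T'^{(1)}z^a$ with $0\le a\le2p-2$, and*
- *objects $kz^a[-i]$ with $i\ge1$ and $a$ in the interval above.*

*Proof.* We may take $T=T(c)$. Note that $U/U_1$ acts trivially on any module whose weights differ by less than $2p$. For $c\ge p-1$, the Tate cohomology vanishes and the claim follows from the facts above.

For $c\le p-2$, the same observation shows that $U/U_1$ acts trivially on each $(T\otimes I^l)^{U_1}$. So the complex is the sum of its shifted cohomology groups. Since $T$ is a single Jordan block for $E$, the groups $\hat H^{2m}$ and $\hat H^{2m+1}$ are one-dimensional, of weights $c-2mp$ and $-c-2-2mp$. ∎

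Let $\mathcal C_r$ be the smallest class of graded $U/U_r$-modules that contains all $T^{(r)}z^a$ with $a\le2q-2$ and is closed under extensions and cokernels of injections. It contains every finite-dimensional module whose weights are all negative.

**Lemma 3.** *If $M$ is good, then $H^i(U_r,M)$ has weights $\le-2$ for $i\ge1$, and $M^{U_r}\in\mathcal C_r$.*

*Proof.* By Lemma 2 and induction on $r$, the complex $R\Gamma(U_r,T)$ is a direct sum of modules $T'^{(r)}z^a$ with $0\le a\le2q-2$, and of objects $kz^a[-i]$ with $i\ge1$ and $a\le-2$. This settles the tilting case.

In general, induct on the length of a tilting resolution, using $0\to M'\to T\to M\to0$. The long exact sequence gives the first claim. The second follows from the exact sequence
$$0\to M'^{U_r}\to T^{U_r}\to M^{U_r}\to H^1(U_r,M'),$$
whose last term has negative weights. ∎

**Lemma 4.** *Let $m\in\{q,Q\}$ and $\bar S=S/(x_a^m,y_a^m)_{1\le a\le n}$. Then $R\Gamma(U_r,\bar S)$ is a finite iterated extension of direct sums of objects $T^{(r)}z^a[-j]$ with $j\ge0$ and $a\ge-jq$.*

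*Proof.* The weights of $k[x,y]/(x^m,y^m)$ are less than $Q$. By Steinberg's tensor product theorem, its composition factors have the form
$$T_0\otimes T_1^{(1)}\otimes\dots\otimes T_r^{(r)}.$$
This form is preserved by tensor products, so $\bar S$ is filtered by such modules.

For such a module, take cohomology of $U_1$, then of $U_2/U_1$, and so on, using Lemma 2 and the projection formula. At the step $U_{c+1}/U_c$, an object $T^{(c)}z^a[-j]$ with $a\ge-jp^c$ produces objects $T'^{(c+1)}z^{a'}[-j-i]$ with $i\ge0$ and
$$a'\ge a-ip^{c+1}\ge-(j+i)p^{c+1}.$$
The factor $T_{c+1}$ is then absorbed into $T'$. ∎

**Proposition 5.** *Let $Z=S^{U_r}$.*

1. *$\hat\Phi Z$ has level $<Q$.*
2. *$\hat\Phi X_r\otimes^L_{S_{r+1}}k$ has level $\ge0$.*

*Proof.* (1) By Lemma 2, $\hat\Phi(T^{(r)}z^a)$ has level at most $a+Q-2q$. This is less than $Q$ when $a\le2q-2$. The property "$\hat\Phi M$ has level $<Q$" passes to extensions and to cokernels of injections, so it holds on $\mathcal C_r$. Each $v$-multidegree of $S$ is a tensor product of symmetric powers of $W$, hence good. Now apply Lemma 3.

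(2) The elements $x_a^Q,y_a^Q$ form a regular sequence in $S$ and are $U_{r+1}$-invariant. Tensoring with their Koszul complex commutes with all the functors involved. So the complex in question is $\hat\Phi R\Gamma(U_r,\bar S)$, with $m=Q$.

For an object $T^{(r)}z^a[-j]$ as in Lemma 4, Lemma 2 shows that its image under $\hat\Phi$ has level at least $a+jQ\ge j(Q-q)\ge0$. ∎

## 4. Two homological lemmas

Put $C=C_{r+1}$. A **cell** is an object $Cv^\mu z^\nu[-i]$. Its generator has level $\nu+iQ$, and the rest of its cohomology has smaller level.

**Lemma 6.** *Let $P$ be a cell whose generator has level $\ell$, and let $M$ have level $<\ell$. Then $\operatorname{Hom}(P,M)=0$. This holds in $D^+(\mathcal A_{r+1})$, and also in the unbounded derived category of graded $S_{r+1}$-modules.*

*Proof.* Let $P=Cz^\nu[-i]$, and resolve $C$ by the Koszul complex on the invariant elements $x_a^Q$. In the equivariant case, $\operatorname{Hom}(P,M)$ is then built from subquotients of the weight $\nu+cQ$ parts of
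$$H^j\big(U/U_{r+1},\,H^{i-c-j}(M)\big),\qquad 0\le c\le n,\quad j\ge0.$$
The augmentation ideal of $k[U/U_{r+1}]=k[s^Q]$ has weights $\le-2Q$. By the normalized Hochschild complex, such a part can be nonzero only if $H^{i-c-j}(M)$ has a weight $\ge\nu+cQ+2jQ$. That class would have level $\ge\ell+jQ$, which is excluded.

In the nonequivariant case only $j=0$ occurs. No boundedness is needed there, because the Koszul complex is finite. ∎

**Lemma 7.** *Let $Y$ be a complex of graded $S_{r+1}$-modules whose $v$-degrees are bounded below. Suppose that $Y$ has level $<Q$ and that $Y\otimes^L_{S_{r+1}}k$ has level $\ge0$. Then $H^*(Y)\cong B\otimes C$ as an $S_{r+1}$-module, for a graded vector space $B$ with levels in $[0,Q)$.*

*Proof.* Let $Y_1$ be the tensor product of $Y$ with the Koszul complex on the $y_a^Q$. Let $Y_2$ be the tensor product of $Y_1$ with the Koszul complex on the $x_a^Q$. Then $Y\subset Y_1\subset Y_2$, and $Y_2$ has level $\ge0$.

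The Koszul generators for the $y_a^Q$ have level $-2Q$. Hence $Y_1/Y$ has level $<-Q$, and $Y_1$ has level $<Q$.

We claim that $Y_1$ has level $\ge0$. Otherwise choose a nonzero class of negative level with the least possible $v$-degree. It dies in $Y_2$, so it is the boundary of a class of $Y_2/Y_1$ of negative level and the same $v$-degree. The Koszul generators for the $x_a^Q$ have level $0$ and positive $v$-degree. So $Y_1$ has a nonzero class of negative level and smaller $v$-degree, a contradiction.

Thus $B=H^*(Y_1)$ has levels in $[0,Q)$. It maps to zero in $H^*(Y_1/Y)$, so a homogeneous basis of $B$ lifts to cocycles of $Y$. This gives a map
$$B\otimes k[y_1^Q,\dots,y_n^Q]\longrightarrow Y$$
which becomes a quasi-isomorphism after tensoring with the Koszul complex on the $y_a^Q$. A nonzero cohomology class of least $v$-degree in its cone would survive that tensor product. So the map is a quasi-isomorphism.

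Finally, $x_a^QB$ has level $\ge Q$, and therefore vanishes in $H^*(Y)$. ∎

## 5. Proof of Theorem B

The case $r=0$ is trivial. Assume the theorem for $r$, and consider the triangle
$$Z\to X_r\to N\to Z[1],\qquad Z=S^{U_r},\quad N=\bigoplus_{j\ge1}G_r^j\otimes C_r[-j].$$

The group $U$ acts trivially on $N$, and $C_r$ is free over $C$. So $P=\hat\Phi N=N\otimes I^\Gamma$ is a direct sum of cells. By (1), these cells correspond to the terms of $f\,u^m$ for $m\in\mathbb Z$. The cells with $m\ge0$ make up the summand $\Phi N$.

Split $P=P^+\oplus P^-$ according to $f=f^++f^-$, and split $\Phi N=P_0^+\oplus P_0^-$ in the same way. The generators of $P^+$ have level $\ge0$, and $P^-$ has level $<0$.

### Step 1: the transgression

Consider the triangle
$$\hat\Phi Z\to\hat\Phi X_r\to P\xrightarrow{\ \partial\ }\hat\Phi Z[1].$$
Use the restriction of $\partial$ to $P^-$ to define $Y$ by a triangle
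$$P^-[-1]\to\hat\Phi Z\to Y\to P^-.$$
By Proposition 5(1), $Y$ has level $<Q$ and $\hat\Phi Z[1]$ has level $<0$.

Forget the group action for a moment. Lemma 6 gives $\partial|_{P^+}=0$, so $\hat\Phi X_r\cong P^+\oplus Y$. By Proposition 5(2), $Y\otimes^Lk$ has level $\ge0$.

Lemma 7 now gives $H^*(Y)=B\otimes C$, with $B$ in levels $[0,Q)$. The map $H^*(Y)\to H^*(P^-)$ vanishes on $B$ for reasons of level, so it is zero. We obtain exact sequences
$$0\to H^i(P^-[-1])\to\hat H^i(Z)\to B^i\otimes C\to0.\tag{4}$$

These are exact sequences in $\mathcal A_{r+1}$, with $U$ acting trivially on $B^i$. Indeed, the nonconstant homogeneous distributions of $U/U_{r+1}$ raise levels by at least $2Q$, so they kill $B$.

### Step 2: formality

We now work in $D^+(\mathcal A_{r+1})$. Put
$$Z'=\tau_{\ge1}\Phi Z=\tau_{\ge1}\hat\Phi Z,\qquad D=\tau_{\ge1}(P^-[-1]),$$
and let $Y'$ be the cone of $D\to Z'$. By (4), its cohomology groups are the $B^i\otimes C$ for $i\ge1$.

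The cells of $H^i(Y')[-i]$ have generators of level $\ge0$, while $(\tau_{<i}Y')[1]$ has level $<0$. By Lemma 6, each map $\tau_{\le i}Y'\to H^i(Y')[-i]$ has a section. Hence
$$Y'\cong\bigoplus_{i\ge1}B^i\otimes C[-i].$$
Since $D[1]$ also has level $<0$, Lemma 6 shows that $Y'\to D[1]$ is zero. So $Z'\cong D\oplus Y'$.

The complex $\Phi N$ lies in cohomological degrees $\ge1$, so $H^0(\Phi Z)=H^0(X_{r+1})$. The octahedral axiom gives a triangle
$$Z'\to\tau_{\ge1}X_{r+1}\to P_0^+\oplus P_0^-\to Z'[1],$$
whose last map is induced by $\partial$. On $P_0^+$ this map is zero, by Lemma 6. On $P_0^-$ it is the composite of the split inclusions
$$P_0^-\subset\tau_{\ge0}P^-=D[1]\subset Z'[1].$$
Therefore
$$\tau_{\ge1}X_{r+1}\cong P_0^+\ \oplus\ Y'\ \oplus\ \big(\tau_{\ge0}P^-/P_0^-\big)[-1].\tag{5}$$
This is a direct sum of cells. There are finitely many in each cohomological degree, since $H^i(U_{r+1},S)$ is finitely generated over $S_{r+1}$.

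### Step 3: characters

Put $b'=t\operatorname{ch}B^1+t^2\operatorname{ch}B^2$. By (4) and the periodicity of Tate cohomology, $\operatorname{ch}B^{i+2}=z^{-2Q}\operatorname{ch}B^i$. So the generators of the three summands in (5) have generating functions
$$\frac{f^+}{1-u},\qquad\frac{b'}{1-u},\qquad\big[tf^-(u^{-1}+u^{-2}+\cdots)\big]_{\ge1}.$$
It remains to prove that $b'=b$. Since $b'$ has levels in $[0,Q)$, it suffices to check (2). From now on set $t=-1$. Congruences are modulo $z^{2Q}-1$, in each $v$-multidegree.

For a finite-dimensional graded $\Gamma$-module $M$,
$$\operatorname{ch}\hat H^2(M)-\operatorname{ch}\hat H^1(M)\equiv(1-z^{-2q})\operatorname{ch}M.$$
Indeed, both sides are additive in short exact sequences, and they agree when $\dim M=1$. Put $\kappa=\prod_a(1-(v_a/z)^Q)=1/\operatorname{ch}C$. Then (4) gives
$$b'-f^-\equiv\kappa\,(1-z^{-2q})\operatorname{ch}Z.\tag{6}$$

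The normalized Hochschild complex of $U_r$ with coefficients in $S$ is finite-dimensional in each multidegree and weight. Taking its Euler characteristic gives
$$\operatorname{ch}Z+g_r\operatorname{ch}C_r=\frac{\operatorname{ch}S}{1+z^{-2}+\dots+z^{-2(q-1)}}.$$
Multiply by $\kappa(1-z^{-2q})$ and use (1) and (6). We get
$$b'+f^+\equiv(1-z^{-2})\,\kappa\operatorname{ch}S.$$

Finally, $\operatorname{ch}S=\prod_a\sum_{c\ge0}\chi_cv_a^c$. For $c\ge Q$ we have $\chi_c-z^{-Q}\chi_{c-Q}=z^{c-Q+1}\chi_{Q-1}$. Hence $\kappa\operatorname{ch}S$ is congruent to $\prod_a\sum_{c\le Q-2}\chi_cv_a^c$ modulo $\chi_{Q-1}$. Since $(1-z^{-2})\chi_{Q-1}\equiv0$, we obtain (2). This proves Theorems B and A. ∎

## 6. Proof of Theorem C

### A tilting subcategory

For every good module $M$,
$$H^j(U,M)\ \text{has weights}\ \le-2j\qquad(j\ge1).\tag{7}$$
Indeed, Lemma 3 with $r$ large gives the bound $-2$. The sequence $0\to kz\to W\to kz^{-1}\to0$ gives exact sequences of weight spaces
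$$H^{j-1}(U,M)_{\nu+2}\to H^j(U,M)_\nu\to H^j(U,M\otimes W)_{\nu+1}.$$
Then (7) follows by induction on $j$ and descending induction on $\nu$.

Let $\mathcal H\subset\mathcal A_0$ consist of the finite direct sums of modules $T(c)\otimes S\,v^\mu z^\epsilon$ with $\epsilon\in\{0,1\}$. It is a Krull–Schmidt category. By (7), there are no higher extensions between its objects. So $K^b(\mathcal H)\to D^b(\mathcal A_0)$ is fully faithful.

The sequence above shows that the image contains every $T\otimes Sz^a$. It therefore contains $M\otimes S$ for every finite-dimensional graded $U$-module $M$. A finitely generated object of $\mathcal A_0$ can be resolved by such modules. Its $2n$-th syzygy is free over $S$, and so is filtered by them. Hence every bounded complex with finitely generated cohomology is represented by a complex over $\mathcal H$.

Such a complex is the direct sum of a contractible complex and a *minimal* one, meaning one with no contractible summand. The minimal complex is unique up to isomorphism.

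### Decomposing the invariants

Fix $r$ and a residue class of the multigrading modulo $q$. Rename $x^q,y^q,s^q$ as $x,y,s$, and replace each grading index $m$ by $\lfloor m/q\rfloor$. This identifies the corresponding part of $\mathcal A_r$ with $\mathcal A_0$. Let
$$Z\to X\to N$$
now denote this part of the triangle $S^{U_r}\to X_r\to\tau_{\ge1}X_r$. By Theorem B and Lemmas 1 and 3, $N$ is a sum of objects
$$C_0z^a[-j],\qquad j\ge1,\quad-(j+n)\le a\le-1.\tag{8}$$

**(a) The minimal complex $A^\bullet$ of $Z$ lies in cohomological degrees $\le0$.** By Lemma 3, each $v$-multidegree of $Z$ is built from modules $Tz^a$ with $a\le1$, by extensions and cokernels of injections. By (7), $H^i(U,T'\otimes Z)$ therefore has negative weights for $i>0$. Thus $\operatorname{Ext}^{i}(\mathcal H,Z)=0$ for $i>0$. If $A^i$ is the last nonzero term, minimality makes $A^i[-i]\to A^\bullet$ nonzero in the homotopy category. So $i\le0$.

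**(b) The objects (8) with $j\ge2n$ split off from $X$.** By (a), it suffices to show that $\operatorname{Ext}^m(C_0z^a,\mathcal H)=0$ for $m\ge j+1$. The Koszul resolution reduces this to the vanishing of
$$H^{m-c}(U,T\otimes S)_{a+c-\epsilon},\qquad0\le c\le n,\quad\epsilon\in\{0,1\}.$$
This follows from (7), since $m-c\ge1$ and $a+c-\epsilon+2(m-c)\ge j-2n+1>0$.

Removing these summands leaves a triangle $Z\to X'\to N'$ of bounded complexes.

**(c) The minimal complex $J^\bullet$ of $X'$ lies in cohomological degrees $\ge0$.** The reduction $\bar J=J\otimes_Sk$ is a minimal complex of sums of modules $Tz^\epsilon$ with $\epsilon\in\{0,1\}$. By (7), these have no higher extensions as graded $U$-modules. So if $\bar J^i$ is the first nonzero term, the map $\bar J\to\bar J^i[-i]$ is nonzero in the derived category.

On the other hand, $\bar J$ is a summand of the relevant part of $R\Gamma(U_r,S/(x_a^q,y_a^q)_a)$. By Lemma 4, this part is built from objects $Tz^a[-j]$ with $j\ge0$ and $a\ge-j$. If $i<0$, then (7) gives
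$$\operatorname{Hom}(Tz^a[-j],T'z^\epsilon[-i])=H^{j-i}(U,T^*\otimes T')_{a-\epsilon}=0.$$
Hence $i\ge0$.

**(d) Conclusion.** By (a) and (c), $N'$ is represented by the cone
$$L^\bullet=(\cdots\to A^{-1}\to A^0\to J^0\to J^1\to\cdots),$$
with $L^0=J^0$ and $Z=\ker(L^0\to L^1)$. The complex $L^\bullet$ is the sum of a contractible complex and the minimal complexes of the summands (8) of $N'$. Up to shifts in $v$, only finitely many objects (8) have $j<2n$. So $Z$ is a sum of modules from a finite list independent of $r$, together with an object of $\mathcal H$ coming from the contractible part.

This last object is a summand of the complex $J^\bullet$. So if it contains $T(c)\otimes Sz^\epsilon$, then a shift of $T(c)^{(r)}$ is a summand of $(S/(x_a^q,y_a^q)_a)^{U_r}$. The weights of that module lie in $[-n(q-1),n(q-1)]$, so $c<n$.

We have shown that *up to Frobenius twist and grading shift, all the modules $S^{U_r}$ are direct sums of members of one finite list in $\mathcal A_0$.*

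### Proof of part (1)

Take $U$-invariants in the last statement. Since $S_r^U$ is the ring of $q$-th powers in $S^U$, the multigraded ring $S^U$ has finite $F$-representation type. We have $k[\mathrm{SL}_2/U]=\operatorname{Sym}W$, and hence
$$S^U\cong(S\otimes\operatorname{Sym}W)^{\mathrm{SL}_2}.$$
By the first fundamental theorem of invariant theory, this is the Plücker algebra of $\mathrm{Gr}(2,n+1)$. The Plücker degree is the degree in $x$. ∎

### Proof of part (2)

By Section 2, $S^U=\bigoplus_\lambda H^0(\mathrm{Fl},\mathcal O(\lambda))$. Its residue classes modulo $q$, viewed as modules over the $q$-th powers, sheafify to the bundles $F^r_*\mathcal O(\lambda)$. So, up to twist, these bundles have only finitely many indecomposable summands $\mathcal E_1=\mathcal O,\dots,\mathcal E_m$.

For $\delta\in\{0,\dots,p-1\}^2$, the bundle $F_*(\mathcal E_a(\delta))$ is again a summand of a Frobenius pushforward of a line bundle. Hence it is a sum of bundles $\mathcal E_{a'}(\gamma)$, with $\|\gamma\|_\infty\le c$ for some constant $c$. The finite set
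$$\Sigma=\{\mathcal E_a(\gamma):\|\gamma\|_\infty\le2c+2\}$$
then has the property that $F_*(\mathcal E(\delta))$ is a sum of members of $\Sigma$ for every $\mathcal E\in\Sigma$.

Let $M_\delta$ be the matrix of these multiplicities. Let $w$ be the indicator vector of $\mathcal O$, and put $c_{i,\sigma}=(\dim H^i(\mathcal E(\sigma)))_{\mathcal E\in\Sigma}$. The formula follows by iterating
$$H^i\big(\mathcal E(\delta+p\lambda)\big)=H^i\big(F_*(\mathcal E(\delta))\otimes\mathcal O(\lambda)\big).$$
All entries are nonnegative, so vanishing of the product depends only on which entries are nonzero. This gives a finite automaton whose states are the subsets of $\Sigma$. ∎
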